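# Le Potier's strange duality on the projective plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the strange duality map on $\mathbb P^2$ is an isomorphism for every orthogonal pair consisting of a class of positive rank and a class of one-dimensional sheaves. We also prove it for two classes of positive rank whenever the theta section is nonzero. An example shows that this last condition is necessary.

## 1. Introduction

We work over $\mathbb C$, on $S=\mathbb P^2$. Tensor products are derived. For $w\in K(S)$ write $r(w)$ for the rank, $d(w)=c_1(w)$, $\mu=d/r$ and $\Delta=\mu^2/2-\mathrm{ch}_2/r$.

Call $w$ *admissible* if it is the class of a Gieseker semistable sheaf of dimension 1 or 2. Let $\mathfrak M(w)$ be the stack of such sheaves and $M(w)$ their moduli space. For a family $\mathcal F$ put $\lambda(v)=\det R\Gamma(\mathcal F\otimes v)^{-1}$.

Let $c,u$ be admissible classes with
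$$r(c)>0,\qquad \chi(c\otimes u)=0,\qquad\text{and either } r(u)=0\text{ or }\mu(c)+\mu(u)>-3 .$$
Outside a subset of codimension at least two in $\mathfrak M(u)\times\mathfrak M(c)$, the complex $R\Gamma(F\otimes G)$ has cohomology only in degrees $0,1$. Its determinant is a section $\theta$ of $\lambda(c)\boxtimes\lambda(u)$, which defines
$$SD_{c,u}:H^0(M(c),\lambda(u))^\vee\longrightarrow H^0(M(u),\lambda(c)).$$
Le Potier's conjecture, formulated for $r(u)=0$ in [Da] and studied for two positive ranks in [BGJ], says that this map is an isomorphism.

**Theorem.** *The map $SD_{c,u}$ is an isomorphism in each of the following cases.*

*(a) $r(u)=0$.*

*(b) $r(u)>0$ and $\theta\ne0$, that is, $R\Gamma(F\otimes G)=0$ for at least one pair of semistable sheaves.*

The condition $\theta\neq0$ in (b) cannot be dropped (§8).

### Previous results

Let $c^r_n$ be the class with rank $r$, $c_1=0$ and $c_2=n$. Let $u_d$ be the one-dimensional class with degree $d$ and $\chi=0$.

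* Danila [Da] proved the conjecture for $(c^2_n,u_d)$ with $n\le5$ and $d\le3$. Abe [Ab1, Ab2] proved further rank-two cases and cases involving moduli spaces of height zero.
* Yuan proved it for $(c^r_n,u_d)$ when $r=1$ [Y1], when $(r,d)=(2,4)$ [Y2], and when $n\in\{r,r+1\}$ or $d\le3$ [Y3]. The paper [Y3] also gives injectivity for all $(c^r_n,u_d)$ and leaves surjectivity open.
* The case of two classes of rank one is classical [MO]. Building on [BGJ], Goller and Lin [GL] proved injectivity when $r(c)=1$ and $c_1(u)$ is sufficiently positive.

Part (a) gives bijectivity for **all** $(c^r_n,u_d)$, and it removes the restrictions $c_1(c)=0$ and $\chi(u)=0$. Part (b) allows arbitrary ranks and needs no asymptotic hypothesis. Of the results listed, we use only those with $r(c)=1$ and $r(u)\le1$.

### Method

Let $e$ be the primitive one-dimensional class orthogonal to $c$. We first prove the duality for $(c,u+ne)$ with $n\gg0$. As in [Y3], we use Derksen–Weyman reciprocity, now extended to a quiver with relations.

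We then descend on $n$. Direct sum with certain sheaves of class $e$ on the coordinate triangle maps a Bridgeland moduli space for $u+ne$ into the one for $u+(n+1)e$. The images are centres of poles of a logarithmic volume form. A vanishing theorem then shows that sections extend from them.

The volume form comes from the Poisson structure of Tyurin and Bottacin [Bo]. For related work on Frobenius splittings see [Pe], which we do not use.

### Conventions

We write $F\perp G$ if $R\Gamma(F\otimes G)=0$, and $\theta_G$ for $\theta(\cdot,G)$. An object is *simple* if its endomorphisms are scalars.

We use the following facts from [DLP, LP, Dr]. The stack $\mathfrak M(w)$ is smooth and irreducible. Either $M(w)$ is a point, represented by a power of an exceptional bundle, or $\chi(w,w)<0$ and the general member is stable. In positive rank, the second case occurs exactly when $\Delta(w)\ge\delta(\mu(w))$, where $\delta>1/2$ is the Drézet–Le Potier function on $\mathbb Q$.

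## 2. Semi-invariants

Fix $k\in\mathbb Z$ and put $P_1=\mathcal O(-k-2)$, $P_2=\Omega^1(-k)$, $P_3=\mathcal O(-k-1)$. Let $Q$ be the quiver $1\to2\to3$ whose arrows are bases of $\mathrm{Hom}(P_1,P_2)$ and $\mathrm{Hom}(P_2,P_3)$. These maps satisfy six relations $\rho_1,\dots,\rho_6$. By Beilinson's theorem, $G\mapsto (H^1(G\otimes P_i))_i$ identifies the heart
$$\mathcal B_k=\langle\mathcal O(k-1)[1],\ \mathcal O(k),\ \mathcal O(k+1)[-1]\rangle$$
with the category of representations of $Q$ satisfying the relations.

For the class $v$ of an object of $\mathcal B_k$, let $\mathrm{Rep}(v)$ be the representation space of $Q$ without relations. Let $J\subset\mathbb C[\mathrm{Rep}(v)]$ be the ideal generated by the entries of the relations.

A *presentation* $\phi$ is a map of projective right $\mathbb CQ$-modules, that is, a matrix of linear combinations of paths. It gives a complex $\bar\phi$ of sums of the $P_i$ in degrees $-1,0$. We call $[\bar\phi]\in K(S)$ the class of $\phi$. It also gives a linear map $\phi(V)$ for each representation $V$. If $V$ corresponds to $G\in\mathcal B_k$, then $\phi(V)$, placed in degrees $0,1$, computes $R\Gamma(\bar\phi\otimes G)$.

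Suppose $w=\sum w_i[P_i]$ and $\chi(v\otimes w)=0$. Let $\mathrm{SI}(v,w)$ be the space of equivariant polynomial maps $\mathrm{Rep}(v)\to\bigotimes(\det V_i)^{w_i}$. We use two theorems, valid for every acyclic quiver [DW, SV].

* **Spanning.** $\mathrm{SI}(v,w)$ is spanned by the functions $\det\phi$ with $\phi$ of class $w$.
* **Reciprocity.** Let $W$ be a representation space of right modules $V'$ whose standard resolutions $\phi_{V'}$ have class $w$. Then $\xi\mapsto\big(V'\mapsto\xi(\det\phi_{V'})\big)$ is an isomorphism from $\mathrm{SI}(v,w)^\vee$ onto the semi-invariants of weight $v$ on $W$.

For admissible $w$, let $t_w$ be the largest root of $\chi(w(t))$. Call $k$ *adapted* to $w$ if $k-1<t_w<k+1$ and $\chi(w(k-1))\le0$. The integer $\lceil t_w\rceil$ is always adapted.

**Lemma 2.1.** *If $k$ is adapted to $w$, there is a space $W=W(w)$ as above such that $V'\mapsto\bar\phi_{V'}$ is a dominant rational map to $\mathfrak M(w)$.*

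*Proof.* For general $F\in\mathfrak M(w)$ and $j\ge k-1$, we have $H^2(F(j))=0$, and at most one of $H^0(F(j))$, $H^1(F(j))$ is nonzero. This is elementary in rank at most one and is [GH] in higher rank; note that $\mu(w)+k-1>-5/2$ in positive rank. Beilinson's theorem gives a resolution of $F$ by an injection
$$P_1^{h^1(F(k-1))}\oplus P_2^{h^0(F(k))}\longrightarrow P_2^{h^1(F(k))}\oplus P_3^{h^0(F(k+1))}.$$
Lift it to a presentation $\phi$. The source has no summand $P_3$, so $\phi$ is injective as a map of $\mathbb CQ$-modules. Its cokernel $V'$ has a dimension vector determined by $w$, and $\bar\phi_{V'}\cong F$. Being a semistable sheaf is an open condition. ∎

The next lemma extends reciprocity to the quiver with relations.

**Lemma 2.2.** *Let $k$ be adapted to $w$, and let $\xi\in\mathrm{SI}(v,w)^\vee$. Suppose the corresponding function on $W(w)$ is the pullback of a rational section $s$ of $\lambda(v)$ on $\mathfrak M(w)$. Then $\xi$ vanishes on $\mathrm{SI}(v,w)\cap J$.*

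*Proof.* Any two presentations of class $w$ have the same terms after adding identity summands. So, once the terms are large enough, a general presentation $\phi$ resolves a general $V'\in W(w)$. For such $\phi$ we have $\xi(\det\phi)=s(\bar\phi)$, because both sides are compatible with isomorphisms and with adding identity summands. The polynomial $\xi(\det\phi)$ therefore depends only on $\bar\phi$, for all $\phi$ of class $w$.

Let $Q^+$ be $Q$ with six new arrows $z_1,\dots,z_6:1\to3$. The equivariant substitution $z=\rho$ maps the ideal of $\{z=0\}$ onto $J$. By reductivity, any $f\in\mathrm{SI}(v,w)\cap J$ equals $f^+|_{z=\rho}$ for a semi-invariant $f^+$ of $Q^+$ with $f^+|_{z=0}=0$. Spanning for $Q^+$ gives $f^+=\sum a_j\det\phi_j$. Hence
$$f=\sum a_j\big(\det\phi_j|_{z=\rho}-\det\phi_j|_{z=0}\big).$$
The two presentations in each bracket give the same complex on $S$, so $\xi(f)=0$. ∎

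For a linear form $\ell$ on $K(S)$, an object of $\mathcal B_k$ is *$\ell$-semistable* if $\ell$ vanishes on it and is $\le0$ on its subobjects [Ki]. We say *$w$-semistable* when $\ell=\chi(w\otimes-)$.

Let $Z$ be the $w$-semistable locus in the scheme defined by $J$, and let $GL$ be the group of changes of basis. For $w'$ orthogonal to $v$, reductivity and Serre's theorem on finitely generated graded modules give
$$\mathrm{SI}(v,w'+nw)/J\ \cong\ H^0\big(Z,\lambda(w'+nw)\big)^{GL}\qquad(n\gg0).\tag{2.1}$$

**Lemma 2.3.** *Suppose $Z$ is normal and irreducible, and that for small $\epsilon>0$ the $(w+\epsilon w')$-semistable locus $Z'\subset Z$ is nonempty. Then, over any open subset of $Z/\!/GL$, every semi-invariant on $Z'$ of weight $aw+bw'$ with $b\ge0$ extends to $Z$.*

*Proof.* Work on an affine open set $Z_f$, where $f$ has weight a multiple of $w$. The quotient of $Z'\cap Z_f$ is $\mathrm{Proj}\bigoplus_{j\ge0}\mathbb C[Z_f]_{jw'}$. A power of the given semi-invariant, multiplied by a power of the unit $f$, has weight $jw'$ with $j\ge0$. It is therefore integral over the normal ring $\mathbb C[Z_f]$. ∎

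## 3. Bridgeland models

Put
$$d^\beta=d-\beta r,\qquad \ell_{\beta,\alpha}=\mathrm{ch}_2-\beta d+\tfrac12(\beta^2-\alpha^2)r,\qquad \nu_{\beta,\alpha}=\ell_{\beta,\alpha}/d^\beta.$$
We use the stability conditions with slope $\nu_{\beta,\alpha}$ on the tilted hearts $\mathrm{Coh}^\beta$ [ABCH, MS].

Let $\mathcal A(x,R)\subset \mathrm{Coh}^x$ be the abelian category of $\nu_{x,R}$-semistable objects of slope $0$. Since walls are nested, these are also the semistable objects of slope $x-\beta$ at every point of the semicircle $(\beta-x)^2+\alpha^2=R^2$.

For $a,b\in\ker\ell_{x,R}$, Riemann–Roch reads
$$\chi(a,b)=(1+R^2)r(a)r(b)-d^x(a)d^x(b)+\tfrac32\big(r(a)d^x(b)-r(b)d^x(a)\big).\tag{3.1}$$
Consequently,
$$\chi(a,a),\chi(b,b)\le0\ \text{ and }\ d^x(a),d^x(b)\ge0\quad\Longrightarrow\quad\chi(a,b)+\chi(b,a)\le0.\tag{3.2}$$

**Lemma 3.1.** *Let $R\ge1/2$.*

1. *If $x-R\le k-1<x+R<k+1$, then $\mathcal A(x,R)$ is the category of $\ell_{x,R}$-semistable objects of $\mathcal B_k$.*
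2. *If $k-1<x-R<k+1\le x+R$, then $\mathcal A(x,R)\subset\mathcal B_k[1]$.*
3. *If $|k-\beta|<1$, the $d^\beta$-semistable objects of $\mathcal B_k$ are the complexes in degrees $0,1$ with $\mathcal H^1$ of finite length and $\mathcal H^0$ zero or torsion-free and slope semistable of slope $\beta$.*
4. *For $A,B\in\mathcal A(x,R)$ we have $\mathrm{Ext}^i(A,B)=0$ unless $i=0,1$.*

*Proof.* If $(\beta-k)^2+\alpha^2<1$, then $\mathcal B_k$ consists of the objects with phases in $(\varphi-1,\varphi]$, for some $\varphi\in(0,1)$ [ABCH, §7]. The objects in (3) are those of phase $0$.

For (1) and (2), choose $(\beta,\alpha)$ on the semicircle near the relevant endpoint. Let $\psi\in(0,1)$ be the phase of $\mathcal A(x,R)$. The form $\ell_{x,R}$ is negative on phases in $(\psi-1,\psi)$ and positive on phases in $(\psi,\psi+1)$. In (1), the inequality $\ell_{x,R}(\mathcal O(k-1)[1])\ge0$ gives $\psi\le\varphi$. In (2), the inequality $\ell_{x,R}(\mathcal O(k+1))\le0$ gives $\psi>\varphi$. Both assertions follow.

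Part (4) is due to Li and Zhao [LZ]; here is a proof. By (1) and Serre duality, it suffices to show $\mathrm{Hom}(B,A(-3))=0$.

If $R>3/2$, the semicircle meets its translate by $-3$. At that point $B$ and $A(-3)$ are semistable of slopes $3/2$ and $-3/2$, which gives the vanishing.

If $R\le3/2$, we can choose $k$ as in (1) and $k'$ as in (2) with $k-3\le k'$: round the endpoints outward if $R\le1$, and inward otherwise. There are then no nonzero maps from the generators of $\mathcal B_{k'}[1]$ to those of $\mathcal B_{k-3}$. ∎

Fix an admissible class $c$ of positive rank, and put
$$x=-\mu(c)-\tfrac32,\qquad R=\sqrt{2\Delta(c)+\tfrac14},\qquad\mathcal A_c=\mathcal A(x,R).$$
Then $\chi(c\otimes-)=r(c)\ell_{x,R}$, and Lemma 3.1(1) applies to any $k$ adapted to $c$.

Let $\mathfrak X(u)$ be the stack of objects of class $u$ in $\mathcal A_c$. It is smooth. Its GIT quotient $X(u)$ is projective and parametrizes Jordan–Hölder equivalence classes. The bundle $\lambda(c)$ descends to an ample line bundle $L$ on $X(u)$, since every stable factor has weight zero.

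**Lemma 3.2.** *If $F\perp G$ for general $G\in\mathfrak M(c)$, then $F$ is a direct sum of shifts of objects of $\mathcal A_c$. If also $F\in\mathrm{Coh}^x$, then $F\in\mathcal A_c$.*

*Proof.* Write $G=\bar\phi$ using Lemma 2.1. The map $\phi(V)$ is bijective for each $\mathcal B_k$-cohomology object $V$ of $F$. It is thus injective on subobjects of $V$, so $V$ is $c$-semistable. By Lemma 3.1(4), $F$ splits into its shifted cohomology objects. ∎

For primitive classes, the next proposition is close to results of [LZ].

**Proposition 3.3.** *Suppose $r(u)\ge0$, $\chi(u,u)<0$, and $\mathfrak X(u)$ contains a simple object. Then $u$ is admissible, and $\mathfrak X(u)$ is irreducible and contains the general member of $\mathfrak M(u)$.*

*Let $\mathcal S^\circ(u)$ be the algebraic space of simple objects in $\mathfrak X(u)\cap\mathfrak M(u)$. The map $g:\mathcal S^\circ(u)\to X(u)$ satisfies $g_*\mathcal O=\mathcal O$. In particular,*
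$$H^0(M(u),\lambda(c))\subset H^0(X(u),L).$$

*Proof.* For $\alpha\ge R$, let $\mathfrak M_\alpha$ be the stack of $\nu_{x,\alpha}$-semistable objects of class $u$. It is smooth of dimension $-\chi(u,u)$. There are finitely many walls, and $\mathfrak M_\alpha=\mathfrak M(u)$ for $\alpha\gg0$. Since $\nu_{x,\alpha}$ is affine in $\alpha^2$, each object is semistable on an interval of values of $\alpha$.

Consider the objects having a filtration with semistable factors of equal slope and of classes $a_1,\dots,a_l$, starting with the subobject. By Lemma 3.1(4), they form a locus of codimension at least
$$-\sum_{i<j}\chi(a_i,a_j).\tag{3.3}$$

*Step 1: off the walls, the general object is stable and the non-simple locus has codimension at least two.* All stable factors have classes in $\mathbb Q_{>0}u$, so all $\chi(a_i,a_j)\le-1$. This gives the first claim. Decomposable objects have codimension at least $-\chi(a_1,a_2)-\chi(a_2,a_1)\ge2$. An indecomposable non-simple object has a nonzero nilpotent endomorphism, hence two isomorphic stable factors. This adds $1-\chi(a_i,a_i)\ge2$ conditions to (3.3).

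*Step 2: the simple objects of $\mathfrak M_\alpha\setminus\mathfrak M_{\alpha+\epsilon}$ have codimension at least two.* Let $F$ be any object of this difference. Let $A\subset F$ be the part of its $\nu_{x,\alpha+\epsilon}$-Harder–Narasimhan filtration with slopes greater than that of $F$, and put $B=F/A$. Both are semistable of the same slope at $\alpha$. The inequality of slopes at $\alpha+\epsilon$ gives
$$\chi(B,A)-\chi(A,B)=3\big(r(B)d(A)-r(A)d(B)\big)\ge3.\tag{3.4}$$
If $\chi(A,B)\ge-1$, it follows that $\mathrm{Hom}(B,A)\ne0$, so $F$ is not simple. Otherwise (3.3) gives codimension at least two.

The two steps show that $\mathcal S^\circ(u)$ is nonempty, and that the corresponding open substack of $\mathfrak M_{R+\epsilon}$ has complement of codimension at least two. In particular, $\mathfrak M_{R+\epsilon}$ is irreducible.

*Step 3: $\mathfrak X(u)=\mathfrak M_R$ is irreducible.* By (3.3), another component would give $A,B$ as in Step 2 with $\chi(A,B)\ge0$. A stable $F_0\in\mathfrak M_{R+\epsilon}$ satisfies $\mathrm{Hom}(A,F_0)=\mathrm{Hom}(F_0,B)=0$. Hence $\chi(A,A)\le\chi(A,u)\le0$ and $\chi(B,B)\le\chi(u,B)\le0$. Now (3.2) contradicts (3.4).

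Finally, functions on $\mathcal S^\circ(u)$ over an open subset of $X(u)$ extend to $\mathfrak M_{R+\epsilon}$ by smoothness, and then to $\mathfrak M_R$ by Lemma 2.3. ∎

Reciprocity, Lemma 2.1 and (2.1) also give the following.

**Lemma 3.4.** *For $j\gg0$, the space $H^0(X(u),L^j)$ is spanned by the sections $\theta_G$ with $G$ a general semistable sheaf of class $jc$.*

## 4. Sheaves on the triangle

Let $E=E_1\cup E_2\cup E_3$ be the coordinate triangle, with nodes $p_1,p_2,p_3$. A sheaf on $E$ has invariants $(d,\chi)$ and slope $\chi/d$. At a node, a pure one-dimensional sheaf is a direct sum of a free module and copies of the structure sheaves of the two branches. We call the latter *branch summands*.

Let $\Gamma$ be the group of autoequivalences of $D^b(E)$ generated by the shift, by $\otimes\mathcal O(1)$, and by the spherical twist
$$T(A)=\mathrm{Cone}\big(R\Gamma(A)\otimes\mathcal O_E\to A\big).$$
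By [HLST, §1], $T^{\pm1}$ takes semistable sheaves, including those of finite length, to semistable sheaves up to a shift that depends only on the slope. The same therefore holds for every element of $\Gamma$.

The following properties are immediate on the generators.

* $\Gamma$ commutes with cyclic permutation of the coordinates.
* $\Gamma$ preserves perfect complexes, and the property that the determinant is a power of $\mathcal O_E(1)$.
* For $\Phi\in\Gamma$, the reversed word $\Psi$ satisfies $R\Gamma(P\otimes\Phi A)\cong R\Gamma(\Psi P\otimes A)$ for perfect $P$.

The two generators other than the shift act by $(d,\chi)\mapsto(d,\chi+d)$ and $(d,\chi)\mapsto(d-3\chi,\chi)$. If $d\neq0$, one can arrange $|\chi|\le|d|/2$, and then lower $|d|$ unless $\chi=0$. So every primitive vector is equivalent to $(1,0)$ or $(0,1)$.

For admissible $w$, put $h=\gcd(r(w),d(w))$. Let $w^\sharp$ be the rank-zero class with invariants $(r(w),-d(w))/h$. It is orthogonal to $w$. Choose $\Phi\in\Gamma$ so that the objects $N_i=\Phi(N_i^0)$ have class $w^\sharp$, where
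$$N_i^0=\mathcal O_{E_i}(-1)\quad\text{(type I)}\qquad\text{or}\qquad N_i^0=\mathcal O_{p_i}\quad\text{(type II)},\qquad i=1,2,3.$$
If $r(w)>0$, choose the shift so that the $N_i$ are sheaves. If $r(w)=0$, take $\Phi=[-1]$. We call $N_1,N_2,N_3$ the *strings* of $w$.

**Lemma 4.1.**

1. *If $r(w)>0$, the strings are pairwise non-isomorphic stable sheaves. Each has two branch summands in total. At each node, their direct sum has one branch summand for each branch.*
2. *Suppose $F\in\mathfrak M(w)$ and $F\perp N_i$ for all $i$. Then $F|_E$ is semistable. Up to shift, $\Psi(F|_E)$ is a rank $h$ bundle trivial on each line (type I), or a sheaf of length $h$ on each line with no support at the nodes (type II).*
3. *A general $F\in\mathfrak M(w)$ satisfies $F\perp N_i$ for all $i$.*

*Proof.* (1) The strings are semistable with primitive invariants, hence stable. They are non-isomorphic because $\Phi$ is an equivalence. The branch summands are determined by the image in the singularity category of the node, on which $\Gamma$ acts by shifts. A shift exchanges the two branches, and $\mathcal O_{p_i}$ is isomorphic there to their sum.

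(2) The complex $P=\Psi(F|_E)$ is orthogonal on $E$ to the $N_i^0$. In type I it restricts on each line to a sum of shifts of $\mathcal O$, so its cohomology sheaves are bundles trivial on each line. In type II its support avoids the nodes.

In both cases the cohomology sheaves are semistable of one slope. Since $\Psi^{-1}P=F|_E$ is a sheaf, only one of them is nonzero. The invariants $(3r(w),3d(w))$ of $F|_E$ have divisibility $3h$, and $\det P$ is a power of $\mathcal O_E(1)$. This gives the rank and the lengths.

(3) If $r(w)=0$, a general support avoids the nodes. Otherwise we may assume that $w$ is the class of a stable sheaf $F$. A general such $F$ is locally free along $E$. Consider the exact sequence
$$\mathrm{Ext}^1(F,F(-E))\xrightarrow{\ \Pi\ }\mathrm{Ext}^1(F,F)\to\mathrm{Ext}^1_E(F|_E,F|_E)\to\mathrm{Ext}^2(F,F(-E))=\mathbb C.\tag{4.1}$$
It shows that restriction is a smooth map to the irreducible stack of bundles on $E$ of rank $r(w)$ and determinant $\mathcal O_E(d(w))$. So it suffices to find one such bundle orthogonal to the strings.

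Take $P=\mathcal O_E^{h}$ in type I. In type II take $P=\mathcal O_{C\cap E}$, with $C$ a general curve of degree $h$. A shift of $\Psi^{-1}P$ is a perfect pure sheaf, hence a vector bundle. It has the required rank, determinant and orthogonality. ∎

## 5. A logarithmic volume form

Call a rational top-degree form *logarithmic* if it has at most a simple pole along every divisorial valuation. A constant linear combination of forms $d\log f_1\wedge\dots\wedge d\log f_m$ is logarithmic. The property can be checked after a finite extension of function fields.

Let $w$ be admissible with $\chi(w,w)<0$, and keep the notation of §4. In Lemma 4.1(2), the object $\Psi(F|_E)$ is described up to conjugacy by matrices:

* in type I, by its monodromy $g\in GL_h$;
* in type II, by $g_1,g_2,g_3\in GL_h$, the actions of cyclically symmetric toric coordinates on the three lines.

Its determinant is fixed. Thus $\det g$, respectively $\det g_1\det g_2\det g_3$, is constant.

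Choose distinct $z_1,\dots,z_{h-1}\in\mathbb C^*$. Let $N^0$ be the direct sum of the three $N_i^0$ and the following sheaves:

* in type I, the line bundles of multidegree zero with monodromies $z_j^{-1}$;
* in type II, the skyscrapers at the points with coordinates $z_j$ on each line.

Put $N=\Phi(N^0)$. It is invariant under cyclic permutation, and its class is $3hw^\sharp=w^\vee-w^\vee(-3)$.

For any family $\mathcal F$ of class $w$, Beilinson's decomposition gives
$$\det R\mathrm{Hom}(\mathcal F,\mathcal F)\cong\det R\mathrm{Hom}(w,\mathcal F)\otimes\det R\mathrm{Hom}(\mathcal F,w).$$
By Serre duality, $\lambda(N)$ is therefore the anticanonical bundle of each of our smooth spaces of simple objects. The section $\theta_N$ is regular on $\mathfrak M(w)$, because $R\Gamma(F\otimes N)$ lies in degrees $0,1$ there.

**Proposition 5.1.** *The section $\theta_N$ is nonzero, and $\Omega_w=1/\theta_N$ is logarithmic.*

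*Proof.* Let $\mathcal M$ be the algebraic space of simple sheaves in $\mathfrak M(w)$. Its regular functions are constant, by the count in Step 1 of Proposition 3.3.

*Step 1: construction of a form.* On the open set where $F\perp N_1,N_2,N_3$, the sequence (4.1) shows that $F\mapsto\Psi(F|_E)$ is a smooth map to the stack of matrices with the determinant constraint above. Let $U$ be the subset where all these matrices have a cyclic vector. Its complement in that open set has codimension at least two.

Taking characteristic polynomials gives a smooth map $\pi:U\to\mathbb B$ to an affine variety with coordinates $y_1,\dots,y_b$. In type I these are the functions $\det(g-z_j)$. In type II they are the $\det(g_i-z_j)$ together with $\det g_1$ and $\det g_2$. Note that $\theta_N$ vanishes wherever some $y_i$ does.

By (4.1), $\ker d\pi=\operatorname{im}\Pi$. Identify $\mathcal O(-E)$ with $\omega_S$ using the form $\eta=d\log s\wedge d\log t$ on $S\setminus E=(\mathbb C^*)^2$. The map $\Pi$ is skew under Serre duality [Bo]. Therefore
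$$\omega(\Pi a,\Pi a')=\operatorname{tr}(a\circ\Pi a')\in H^2(\omega_S)=\mathbb C$$
is a nondegenerate relative 2-form for $\pi$. If the fibres have dimension $2m$, put
$$\Omega=\omega^m\wedge d\log y_1\wedge\dots\wedge d\log y_b\ne0.$$

*Step 2: $\Omega$ is logarithmic.* We use a relative form of the usual comparison between trace forms and zero-cycles; compare [HL, Ch. 10].

Take a small affine étale chart $U'\to U$ with a universal sheaf $\mathcal F$. Cyclic matrices are locally conjugate to their companion matrices. So we may assume that $\mathcal F$ is *framed*, meaning that $\mathcal F|_{U'\times E}$ is identified with a pullback from $\mathbb B\times E$.

For $n\gg0$, lift generators of $\mathcal F(n)|_{U'\times E}$ that come from $\mathbb B\times E$, and add generators of $\mathcal F(n)(-E)$. This gives an exact sequence of framed families
$$0\to\mathcal K\to\mathcal O(-n)^{\oplus l}\to\mathcal F\to0$$
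with $\mathcal K$ locally free. Repeating the construction for $\mathcal K$ gives a map $f:U'\times S\to\mathrm{Gr}$ to a Grassmannian. The universal quotient $\mathcal Q$ pulls back to a twist of $\mathcal K$, and $f|_{U'\times E}$ factors through $\mathbb B\times E$.

Along a fibre $U'_y$ of $\pi$, the Kodaira–Spencer class of any framed family lifts to $\mathrm{Ext}^1(F,F(-E))$. The trace formula of Step 1 thus defines a 2-form for every framed family, and this form is additive in exact sequences. So $\omega$ is minus the form attached to $f^*\mathcal Q$.

The derivative of $f$ along $U'_y$ vanishes on $E$. It gives a map $f^*\Omega^1_{\mathrm{Gr}}\to\Omega^1_{U'_y}\boxtimes\mathcal O(-E)$, which takes the Atiyah class of $\mathcal Q$ to the lifted Kodaira–Spencer class. Hence, up to a universal constant, $\omega$ is the image of $\mathrm{ch}_2(\mathcal Q)$ under
$$H^2(\mathrm{Gr},\Omega^2)\longrightarrow H^0(U'_y,\Omega^2)\otimes H^2(S,\mathcal O(-E)).$$

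Write $\mathrm{ch}_2(\mathcal Q)$ as a linear combination of general translates of Schubert varieties $\Sigma$ of codimension two. Apply Kleiman transversality, shrink $U'$, and pass to an étale cover. Each $f^{-1}(\Sigma)$ is then a transverse preimage and a disjoint union of graphs of maps $p:U'\to S\setminus E$.

Near such a graph, the cycle class with supports is the generalized fraction
$$\begin{bmatrix}d(s-s(p))\wedge d(t-t(p))\\ s-s(p),\quad t-t(p)\end{bmatrix}.$$
Take its component along $U'_y$, multiply by $\eta$, and take the residue on $S$. The result is $p^*\eta$. Thus $\omega$ is the restriction to the fibres of a constant linear combination of the forms $p^*\eta$. It follows that $\Omega$ is logarithmic.

*Step 3: comparison.* The poles of $\Omega$ on $\mathcal M$ are simple and lie in $\{\theta_N=0\}$. Hence $\theta_N\Omega$ is a regular function, and so a constant. It is nonzero because $\theta_N\neq0$ at the points of $U$ where all $y_i\ne0$. ∎

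Call a pair $(c,u)$ as in §1 *good* if $\theta\ne0$, $\chi(u,u)<0$, and either $r(u)=0$ or $\mu(c)+\mu(u)>0$. Lemma 3.2 shows that Proposition 3.3 applies to good pairs.

Let $e=c^\sharp$, and let $C_1,C_2,C_3$ be the strings of $c$. They lie in $\mathcal A_c$ by Lemmas 4.1 and 3.2. We obtain injective morphisms
$$j_i:X(u)\to X(u+e),\qquad F\mapsto F\oplus C_i,$$
with $j_i^*L\cong L$. Let $Y_i$ be the image of $j_i$.

**Proposition 5.2.** *If $(c,u)$ is good, so is $(c,u+e)$. Each $Y_i$ is the centre on $X(u+e)$ of a divisorial valuation of $\mathbb C(M(u+e))$ along which $\Omega_{u+e}$ has a pole.*

*Proof.* Write $C=C_i$, with invariants $(a,b)$. Let $r,d$ be the rank and degree of $w=u+e$.

Take $F\in\mathfrak M(u)$ general. Then $\mathrm{Hom}(C,F)=\mathrm{Hom}(F,C)=0$. For $r=0$ this follows from the supports. For $r>0$, the sheaf $F$ is torsion-free and $F|_E$ is semistable of slope $\mu(u)>-\mu(c)=b/a$.

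By (3.1) and (3.2), $\chi(e,u)<0$ and $\chi(w,w)<0$. So there are nonsplit extensions
$$0\to F\to\widetilde F\to C\to0.$$
Each is a simple object of $\mathcal A_c$ and is orthogonal to a general $G\in\mathfrak M(c)$. Proposition 3.3 shows that $(c,w)$ is good.

Let $\mathcal S$ be the smooth space of simple objects of $\mathfrak X(w)$, and let $\mathcal Y\subset\mathcal S$ be the irreducible locus of these extensions. Its image is dense in $Y_i$. Since $\mathrm{Hom}(\widetilde F,C)=\mathbb C$, its dimension is $-\chi(u,u)-\chi(e,u)$. Hence
$$\operatorname{codim}\mathcal Y=1-\chi(w,e)=1+da-rb.$$

Let $N$ be the object attached to $w$ above. We claim that $R\Gamma(\widetilde F\otimes N)$ lies in degrees $0,1$, and that
$$h^1(\widetilde F\otimes N)\ge h^1(C\otimes N)\ge1+da-rb.\tag{5.1}$$
Granting this, $\theta_N$ is locally the determinant of a square matrix whose corank along $\mathcal Y$ is at least $\operatorname{codim}\mathcal Y$. It therefore vanishes there to at least that order. The form $1/\theta_N$ then has a pole along the exceptional divisor of the blow-up of $\mathcal Y$, as required.

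The complex $R\Gamma(F\otimes N)$ lies in degrees $0,1$. So it suffices to prove the claim for $C$.

*Case $r=0$.* Here $N[1]$ consists of the three nodes and $d-1$ smooth points on each line. The sheaf $C$ has a locally free resolution of length one on $S$, which gives the assertion about degrees. The number $h^1(C\otimes N)$ is the sum of the fibre dimensions of $C$ at these points. The smooth points contribute $(d-1)a$. By Lemma 4.1(1), the nodes contribute $a+1$. This gives (5.1).

*Case $r>0$.* The sheaf $N^D=\mathcal Ext^1(N,\omega_S)$ is semistable of slope $d/r>b/a$. Thus
$$H^{-1}(C\otimes N)=\mathrm{Hom}(N^D(3),C)=0,$$
which gives the assertion about degrees.

For a pure sheaf $A$ on $E$, let $\deg_jA$ be the degree of $A|_{E_j}$ modulo torsion. Let $f(A)$ be the sum of its free ranks at the three nodes. Comparison with the normalization of $E$ gives
$$\chi(A)=\sum_j\deg_jA+d(A)-f(A).$$
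By Lemma 4.1(1), $f(C)=a-1$, so $\sum_j\deg_jC=b-1$. The sheaf $N$ has rank $r$ on each line, free rank $r-1$ at each node, and $\chi(N)=-3d$. Cyclic symmetry gives $\deg_jN=-d-1$.

Let $A$ be the underived tensor product of $C$ and $N$, modulo its zero-dimensional torsion. Then
$$\chi(A)=r(b-1)-a(d+1)+ra-(r-1)(a-1)=rb-da-1.$$
Since $h^1(C\otimes N)=h^1(A)\ge-\chi(A)$, this gives (5.1). ∎

## 6. Extension of sections

We use the theorem of Kollár, Ambro and Fujino [Fu, Theorem 6.3]. Let $q:\widetilde M\to X$ be a morphism of projective varieties with $\widetilde M$ smooth, and let $D$ be a reduced simple normal crossing divisor on $\widetilde M$. Then:

* the support of every nonzero local section of $R^jq_*\omega_{\widetilde M}(D)$ contains the image of a stratum of $(\widetilde M,D)$, where $\widetilde M$ itself counts as a stratum;
* $H^i(X,L\otimes R^jq_*\omega_{\widetilde M}(D))=0$ for $i>0$ and $L$ ample.

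**Proposition 6.1.** *Let $(c,u)$ be good.*

1. *The map $j_1^*:H^0(X(u+e),L)\to H^0(X(u),L)$ is surjective.*
2. *Let $t_1,t_2\in H^0(X(u),L)$. Suppose that, viewed on $Y_1$ and $Y_2$ through $j_1$ and $j_2$, they agree at every point of $Y_1\cap Y_2$. Then some $t\in H^0(X(u+e),L)$ satisfies $j_1^*t=t_1$ and $j_2^*t=t_2$.*

*Proof.* Put $X=X(u+e)$, and let $Y=Y_1$ in (1) and $Y=Y_1\cup Y_2$ in (2). If one of these $Y_i$ is all of $X$, then $j_i$ is an isomorphism by normality and the assertion is immediate. Assume $Y\ne X$.

Choose a smooth projective model $\widetilde M$ of $M(u+e)$ with a morphism $q:\widetilde M\to X$ such that:

* the valuations of Proposition 5.2 and all prime divisors of $\mathcal S^\circ(u+e)$ appear as divisors on $\widetilde M$ (only finitely many are missing from any given model);
* $q^{-1}(Y)$ is a divisor whose union with the support of $\operatorname{div}\Omega_{u+e}$ has simple normal crossings.

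Write $\operatorname{div}\Omega_{u+e}=D_0-D'-D''$. Here $D_0$ is the divisor of zeros, $D'$ consists of the poles contained in $q^{-1}(Y)$, and $D''$ consists of the other poles. The divisor $D'+D''$ is reduced by Proposition 5.1, and $q(D')=Y$ by Proposition 5.2.

The form has no zeros on $\mathcal S^\circ(u+e)$. Proposition 3.3 therefore gives $q_*\mathcal O(D_0)=\mathcal O_X$. Push forward the sequence
$$0\to\omega_{\widetilde M}(D'')\to\mathcal O(D_0)\to\mathcal O_{D'}(D_0)\to0.$$
No stratum of $(\widetilde M,D'')$ lies in $q^{-1}(Y)$. So the connecting map to $R^1q_*\omega_{\widetilde M}(D'')$, whose image is supported on $Y$, is zero. The vanishing theorem now gives a surjection
$$H^0(X,L)\to H^0\big(D',q^*L\otimes\mathcal O(D_0)\big).$$
In particular, every section of $q^*L|_{D'}$ comes from $X$.

If a component of $D'$ maps into $Y_i$, this map lifts uniquely through $j_i$. Indeed, the reduced fibre product is finite and bijective over that smooth component, hence isomorphic to it. So the given sections pull back to the components of $D'$. They agree pointwise on intersections, and therefore glue on the simple normal crossing divisor $D'$. Lifting the glued section to $X$ proves both assertions. ∎

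## 7. Proof of the Theorem

### 7.1. Reductions

In case (a), $u=ne$ for some $n>0$. The sheaf $C_1^{\oplus n}$ is semistable and orthogonal to a general $G\in\mathfrak M(c)$. So $\theta\ne0$ in both cases.

If $r(u)>0$ and $-3<\mu(c)+\mu(u)<0$, then $\theta$ has no zeros in codimension one, by semistability. Both line bundles are then trivial and the theorem holds. It also holds if both moduli spaces are points. We exclude these cases.

Suppose $M(c)$ is a point. Then so is every $M(jc)$, and Lemma 3.4 gives $h^0(X(u),L^j)\le1$ for $j\gg0$. Proposition 3.3 gives $h^0(M(u),\lambda(c))=1$, which proves the theorem. The case where $M(u)$ is a point is symmetric.

We may now assume that both spaces have positive dimension. If $r(u)>0$, Riemann–Roch gives $\mu(c)+\mu(u)>0$. So the pair is good.

If $r(c)=r(u)=1$, the duality is the wedge pairing between complementary exterior powers of some $H^0(\mathcal O(j))$ [MO]. If $r(c)=1$ and $r(u)=0$, a twist reduces to $(c^1_n,u_d)$, which is treated in [Y1, §§4.1, 4.3]. Exchanging $c$ and $u$ if necessary, we may assume $r(c)\ge2$.

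Put $u_n=u+ne$. Every pair $(c,u_n)$ with $n\ge0$ is good. Set
$$H_n=H^0(M(c),\lambda(u_n)),\qquad H'_n=H^0(X(u_n),L).$$
Let $\sigma_n:H_n^\vee\to H'_n$ be $SD_{c,u_n}$ followed by the inclusion of Proposition 3.3. It suffices to prove that $\sigma_0$ is bijective.

### 7.2. Large $n$

**Proposition 7.1.** *The map $\sigma_n$ is bijective for $n\gg0$.*

*Proof.* Choose $k$ with $|k-\mu(c)|<1$. It is adapted to $u_n$ for $n\gg0$. Let $Z\subset\mathrm{Rep}(c)$ be the $e$-semistable locus of the scheme defined by $J$. Its objects $G$ are described by Lemma 3.1(3), with $\beta=\mu(c)$.

*The scheme $Z$ is normal and irreducible.* Put $r=r(c)$. Consider the stratum where $\mathcal H^1(G)$ has length $l$. The stack of the sheaves $\mathcal H^0(G)$ has dimension $-\chi(c,c)-2rl$. The stack of sheaves of length $l$ has dimension $l$, by the dimension formula for the commuting variety. The extensions contribute $rl$. The stratum thus has stack dimension
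$$-\chi(c,c)-(r-1)l.$$
The expected dimension given by the relations is $-\chi(c,c)$. So $Z$ is a local complete intersection in which the stratum $l=0$ is dense. That stratum consists of slope semistable sheaves, and it is smooth and irreducible [HiL].

The only other stratum that can contain a divisor has $r=2$ and $l=1$. At its generic points, $G$ is a nonsplit extension of $\mathcal O_p[-1]$ by a sheaf locally free at $p$. Then $\mathrm{Hom}(\mathcal O_p[-1],G(-3))=0$ and $\mathrm{Hom}(\mathcal H^0G,G(-3))=0$, so $\mathrm{Ext}^2(G,G)=0$. Thus $Z$ is smooth in codimension one, and hence normal.

*Description of $H_n$.* Let $w'$ be a class of positive rank orthogonal to $c$. For a subobject $G'\subset G$ with $\chi(e\otimes G')=0$, we have
$$\chi(w'\otimes G')=r(w')\big(\chi(G')-r(G')\chi(c)/r\big).$$
This is positive for $G'=\mathcal H^0G$ when $l>0$. When $l=0$, it is the usual test for Gieseker semistability. So the $(e+\epsilon w')$-semistable locus of $Z$ presents $\mathfrak M(c)$. Since $r(u_n)\ge0$, Lemma 2.3 and (2.1) give
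$$H_n=\mathrm{SI}(c,u_n)/J\qquad(n\gg0).$$

*An inverse to $\sigma_n$.* Let $s\in H'_n$. By Lemma 3.4, a power of $s$ is a linear combination of sections $\theta_G$ with $G$ semistable of slope $\mu(c)$. Such $G$ lie in $\mathcal B_k$, so each $\theta_G$ pulls back to a polynomial on $W(u_n)$. Hence $s$ also pulls back to a polynomial on $W(u_n)$.

By reciprocity, $s$ determines an element of $\mathrm{SI}(c,u_n)^\vee$. By Lemma 2.2, this element lies in $H_n^\vee$. We obtain an injection $H'_n\to H_n^\vee$, which by construction is a left inverse of $\sigma_n$. ∎

### 7.3. Descent

Let $m_i:H_n\to H_{n+1}$ be multiplication by the nonzero section $\theta_{C_i}$. It is injective. Since $\theta_{F\oplus C_i}=\theta_F\theta_{C_i}$, we have, up to nonzero scalars which we suppress,
$$j_i^*\circ\sigma_{n+1}=\sigma_n\circ m_i^\vee.\tag{7.1}$$
By Propositions 6.1(1) and 7.1 and descending induction, **every $\sigma_n$ is surjective**. It remains to prove that $\sigma_0^\vee:(H'_0)^\vee\to H_0$ is surjective.

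Assume first that $\Delta(c)>\delta(\mu(c))$. We claim that the $C_i$ are stable in $\mathcal A_c$. There is an admissible class with the same slope as $c$ and smaller discriminant, and it has the same strings. So $C_i$ is $\nu_{x,\alpha}$-semistable for some $\alpha<R$, and also for $\alpha\gg0$. Slopes are affine in $\alpha^2$, so a subobject with the same slope at $R$ has the same slope for all $\alpha$. Its class is then proportional to $e$. Since $e$ is primitive, the claim follows.

Suppose that $\sigma_{n+1}^\vee$ is surjective, and let $s\in H_n$. Write $m_is=\sigma_{n+1}^\vee(\xi_i)$ for $i=1,2$. Since $m_2m_1s=m_1m_2s$ and $\sigma_{n+2}^\vee$ is injective, (7.1) gives
$$\xi_1\circ j_2^*=\xi_2\circ j_1^*\quad\text{on }H'_{n+2}.\tag{7.2}$$

Let $f\in H'_{n+1}$ satisfy $j_1^*f=0$. Suppose $j_2(F)\in Y_1$ for a point $F\in X(u_{n+1})$. Since $C_1$ and $C_2$ are distinct stable objects, $C_1$ is a stable factor of $F$. Hence $f(F)=0$.

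Proposition 6.1(2) therefore gives $t\in H'_{n+2}$ with $j_1^*t=0$ and $j_2^*t=f$. By (7.2), $\xi_1(f)=0$.

Thus $\xi_1=\xi\circ j_1^*$ for some $\xi\in(H'_n)^\vee$. Then $m_1s=m_1\sigma_n^\vee(\xi)$, and so $s=\sigma_n^\vee(\xi)$. Descending induction proves the theorem in this case.

### 7.4. The case of height zero

Finally suppose $\Delta(c)=\delta(\mu(c))$. We show directly that the sections $\theta_F$ with $F\in\mathfrak X(u)$ span $H_0$. This is equivalent to the surjectivity of $\sigma_0^\vee$.

By Drézet [Dr, Theorems 1 and 2], there is an exceptional bundle $\mathcal E$ with $|\mu(c)-\mu(\mathcal E)|<r(\mathcal E)^{-2}$ such that one of the following holds.

* (i) $\mu(c)\le\mu(\mathcal E)$, and $R\mathrm{Hom}(\mathcal E,G)=0$ for all $G\in\mathfrak M(c)$.
* (ii) $\mu(c)>\mu(\mathcal E)$, and $R\mathrm{Hom}(G,\mathcal E)=0$ for all $G\in\mathfrak M(c)$.

The corresponding orthogonal category is the derived category of a Kronecker quiver, and $\mathfrak M(c)$ is a stack of semistable Kronecker modules. In case (ii) all the sheaves are locally free, and the statement is the dual of (i).

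Put $A=\mathcal E^\vee$ and $m=\chi(A,u)$ in case (i). Put $A=\mathcal E^\vee(-3)[1]$ and $m=\chi(u,A)$ in case (ii). Then $A\in\mathcal A_c$ by Lemma 3.2, and $\theta_A$ has no zeros on $M(c)$.

We check that $m\ge0$. It equals $\chi(u\otimes\mathcal E)$ in case (i) and $-\chi(u\otimes\mathcal E)$ in case (ii). In case (i), and whenever $r(u)=0$, the inequality follows from Riemann–Roch, using $\chi(u\otimes c)=0$ and $\Delta(\mathcal E)<\Delta(c)$.

In case (ii) with $r(u)>0$, we have $\chi(\mathcal E,G)>0$, so there is a nonzero map $\mathcal E\to G$. It is injective, since no fraction with denominator smaller than $r(\mathcal E)$ lies in $(\mu(\mathcal E),\mu(c)]$. For general $F$ and $G$ we get $H^0(F\otimes\mathcal E)\subset H^0(F\otimes G)=0$. As $H^2(F\otimes\mathcal E)=0$ too, we have $m\ge0$.

By [DW], $H_0$ is spanned by nonzero determinants of complexes $R\mathrm{Hom}(K',-)$. Here $K'$ is a Kronecker module with $\chi(K',-)=\chi(u\otimes-)$ on the Kronecker category. Define
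$$K=\mathrm{Cone}\big(R\mathrm{Hom}(A,K'^\vee)\otimes A\to K'^\vee\big)\ \text{ in case (i)},\qquad K=K'^\vee\ \text{ in case (ii)}.$$
The contravariant functor $K'\mapsto K$ is fully faithful. The object $K$ has class $v=u-m[A]$, and the determinant in question is $\theta_K$.

The Euler form of the Kronecker quiver has determinant $1$. Since $\chi(K',c)=0$ and $\chi(c,c)<0$, we get $\chi(v,v)=\chi(K',K')\le0$. Therefore
$$\chi(u,v)+\chi(v,u)=\chi(u,u)+\chi(v,v)-m^2<0,$$
and (3.2) forces $d^x(v)>0$.

By Lemma 3.2, $K$ is a direct sum of shifts of objects of $\mathcal A_c$. Every summand $K''$ of $K'$ has $\chi(K'',c)=0$, so every summand of $K$ has class a positive multiple of $v$. All the shifts are therefore even. Removing them gives $K_0\in\mathcal A_c$ of class $v$ with $\theta_{K_0}$ proportional to $\theta_K$.

The object $K_0\oplus A^{\oplus m}$ lies in $\mathfrak X(u)$, and its theta section is again proportional to $\theta_K$. So $\sigma_0^\vee$ is surjective, and the Theorem is proved. ∎

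## 8. The hypothesis in (b) is necessary

In coordinates $(r,c_1,\chi)$, take $c=(4,1,3)$ and $u=(5,1,1)$. Their discriminants are $21/32=\delta(1/4)$ and $28/25>1$, so both classes are admissible. We have
$$u=4c^\sharp+5[\mathcal O(-3)],$$
and $R\Gamma(G(-3))=0$ for every $G\in\mathfrak M(c)$. Thus $\chi(c\otimes u)=0$. Moreover $\lambda(u)\cong\lambda(c^\sharp)^4$, which has a nonzero section by Lemma 4.1(3).

On the other hand, every semistable sheaf of class $c$ or $u$ has a nonzero global section. Hence $\theta=0$. So $SD_{c,u}$ is the zero map on a nonzero space.
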